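# Fast Counting and Locating within the Space of Any Macro Scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a text of length $n$ given by a bidirectional macro scheme with $b$ phrases can be replaced by an index of $O(b)$ words that counts the occurrences of any pattern of length $m$ in time $O(m+\log^{O(1)}n)$. Each occurrence is then located in time $O(\log^\epsilon n)$. Queries are deterministic and the bounds are worst-case. In particular, the space can be $O(z)$, where $z$ is the size of the Lempel–Ziv parse. Earlier indexes that count without listing the occurrences need the space of an entropy encoding, a grammar, or a run-length Burrows–Wheeler transform, each of which can be asymptotically larger. Our main tool is an identity that expresses every local statistic of the text as a weighted sum over $O(b)$ short strings.

## 1 Introduction

A self-index replaces a text $T$ by a data structure that can reproduce $T$, *count* the occurrences of a pattern $P$, and *locate* them. One wants it to be as small as the compressed text and as fast as a suffix tree, which counts in time $O(m)$ for $m=|P|$.

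For statistical compression this goal is close to being met. For example, Munro, Navarro and Nekrich [19] count in time $O(m+\log\log_w\sigma)$ within $nH_k(T)+o(n\log\sigma)$ bits, where $\sigma$ is the alphabet size, $w$ the word size, and $H_k$ the empirical entropy. Repetitive texts, however, can be compressed exponentially further by cutting them into phrases that are copied from elsewhere in the text. Such a parse is a *bidirectional macro scheme* [25]. The best known example is the Lempel–Ziv (LZ77) parse, with $z$ phrases. Indexes built directly on a parse [13, 18] meet two obstacles:

- Reading one text symbol may require following a long chain of copies.
- The number of times a substring is copied depends on where it starts and ends, so occurrences are counted by listing them.

The usual remedy is to move to a more regular representation, such as a grammar, which can cost a logarithmic factor in space [5]. We show that this cost is unnecessary.

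**Theorem 1.** *There is a constant $c$ such that the following holds for every constant $\epsilon>0$. Given a macro scheme with $b$ phrases for a text $T$ of length $n$, we can build in expected polynomial time an index of $O(b)$ words that*

1. *counts the occurrences of a pattern of length $m$ in time $O(m+\log^c n)$;*
2. *locates its $occ$ occurrences in time $O(m+\log^c n+occ\log^\epsilon n)$;*
3. *extracts the $\ell$ symbols before or after any phrase boundary in time $O(\ell)$, and any substring of length $\ell$ in time $O(\ell+n/b)$.*

*Queries are deterministic, always correct, and take the stated time in the worst case.*

The counting time is optimal for patterns of length at least $\log^c n$ that are given one symbol per word.

We start from an Euler tour of the forest that links each text position to the position it copies. In tour coordinates, moving one symbol to the right is a permutation made of $O(b)$ translations. Summing by parts along the tour turns a count over the whole text into a weighted count over $O(b)$ short strings. This leads to structures of about $b$ words for each of logarithmically many pattern lengths, which is still too much. For counting we shrink them by function inversion. For locating we replace them by order-preserving codes whose lengths telescope across the scales. Finally, we index a shortened text in the same way, which makes the polylogarithmic overhead additive.

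## 2 Related Work

Let $r$ be the number of runs in the Burrows–Wheeler transform of $T$, $g_{rl}$ the size of a run-length grammar for $T$, and $\delta$ its substring complexity. Table 1 lists the main earlier bounds.

| Index | Space (words) | Counting | Locating |
|---|---|---|---|
| Run-length BWT [10, 22] | $r$ | $m(1+\log\log_w\sigma)$ | counting $+\,occ$ |
| Grammars [7, 21] | $g_{rl}$ | $m\log^{2+\epsilon}n$ | $m\log n+occ\log^\epsilon n$ |
| Locally consistent grammars [15] | $\delta\log\frac{n\log\sigma}{\delta\log n}$ | $m+\log^{2+\epsilon}n$ | $m+(occ+1)\log^\epsilon n$ |
| LZ77 parse of height $H$ [18] | $z$ | by locating | $m^2H+(m+occ)\log z$ |
| **Theorem 1** | $b$ | $m+\log^c n$ | counting $+\,occ\log^\epsilon n$ |

*Table 1: Asymptotic bounds of indexes for repetitive texts. The height $H$ can be polynomial in $n$.*

The LZ77 parse is a macro scheme, and $z$ is at most a constant times either of the two grammar sizes in the table [15, 20]. The Burrows–Wheeler transform induces a scheme with $O(r)$ phrases [20]. Taking the smaller of the two schemes, our index is within a constant factor of every space bound in the table, on every text. For $\sigma=n^{o(1)}$ and $k=o(\log_\sigma n)$ it also fits in $O(nH_k(T))+o(n\log\sigma)$ bits [16]. The fast LZ77 indexes of Bille et al. [4] use about $z\log(n/z)$ words or more, and the recent index of Kosolobov [17] uses $O(\delta\log(n/\delta))$. Earlier indexes remain better in other respects: our additive term is larger, and we do not offer fast construction or polylogarithmic random access.

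We use several known ideas. Primary and secondary occurrences are due to Kärkkäinen and Ukkonen [13]. Our anchors and cuts are variants of minimizers [23] and synchronizing sets [14]. Function inversion [12, 8] was applied to implicit range searching by Aronov et al. [2] and to text indexing by Bibbens et al. [3]. The permutation of Section 4 resembles the LF mapping of the $r$-index [10]. Viewing a system of interval identifications as a complex of bands is familiar from topology [1].

## 3 Preliminaries

We use a RAM with words of $\Theta(\log n)$ bits and an integer alphabet of size $n^{O(1)}$, and assume that $n$ exceeds a suitable constant. The scratch space of a query is not part of the index. The notation $\tilde O$ hides factors $\log^{O(1)}n$.

We write $S[i..j)$ for $S[i]\cdots S[j-1]$. The text $T[0..n)$ begins with a sentinel $\diamond$ that occurs nowhere else and in no pattern. We may therefore read $T$ cyclically without creating occurrences. We assume $1\le m<n$.

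Section 8 needs slightly more general patterns. Let $<_L$ and $<_R$ be two orders on the alphabet, with constant-time comparisons. A *range pattern* is a single symbol or a sequence $\Pi=I\,Q\,J$. Here the *core* $Q$ is a possibly empty string, $I$ is an interval of $<_L$, and $J$ is an interval of $<_R$; none contains $\diamond$. The pattern has length $m=|Q|+2$ and matches the strings $aQa'$ with $a\in I$ and $a'\in J$. Ordinary patterns are a special case.

### 3.1 Macro Schemes

A macro scheme partitions $[0,n)$ into $b$ intervals called *phrases*. An *explicit* phrase has length 1 and stores its symbol. A *copy* phrase $j$ stores a shift $d_j$ such that $T[p]=T[p+d_j]$ for all its positions $p$. Its *source* is the phrase shifted by $d_j$, and $p+d_j$ is the *parent* of $p$. The parent relation must be acyclic. It thus forms a forest whose roots are the explicit positions, and all positions of a tree hold the same symbol.

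### 3.2 Periods

Fix an integer *scale* $h\ge1$. A string is *periodic* if it has a period at most $h$, and *aperiodic* otherwise. A *window* is a substring of length $3h$; window $x$ is the one starting at $x$. Position $x$ is an *edge* if exactly one of the windows $x$ and $x+1$ is periodic. The theorem of Fine and Wilf [9] gives the following.

**Fact 2.** *If two periodic substrings overlap in at least $2h$ positions, they have the same shortest period, and it is a period of their union.*

Hence a string all of whose windows are periodic is itself periodic, and any $h$ consecutive positions include at most two edges. Also, aperiodic windows at distance at most $h$ are distinct strings.

Let $S$ be periodic, with $|S|\ge3h$ and shortest period $p$. Its *root* $R$ is the least rotation of $S[0..p)$. Its *shape* is the unique triple $(\alpha,q,\beta)$ with $0\le\alpha,\beta<p$ and $S=R[p-\alpha..p)\,R^q\,R[0..\beta)$. Since $R$ is primitive, it occurs in $S$ only at the $q$ displayed places. Therefore a string with the same root and shape $(\alpha_0,q_0,\beta_0)$ occurs in $S$ exactly

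$$\max\{0,\;q-q_0+1-[\alpha<\alpha_0]-[\beta<\beta_0]\}\tag{1}$$

times, at positions in arithmetic progression. A *run* is a maximal periodic substring of length at least $3h$. Runs of $T$ avoid $\diamond$, and a run $T[u..v)$ has a left edge $u-1$ and a right edge $v-3h$.

### 3.3 Data Structures

We use standard static linear-space structures for perfect hashing and range maxima, with $O(1)$ query time, and for predecessor search, with $O(\log\log n)$ query time. We also use three published results.

- **Move structures [22].** Let $\pi$ be a permutation of $[0,N)$ that is a translation on each of $k$ intervals partitioning $[0,N)$. There are a refinement into $O(k)$ intervals and an $O(k)$-word structure that maps $x$ and its interval to $\pi(x)$ and its interval in $O(1)$ time.
- **Range reporting [6].** We can store $k$ points of a $k\times k$ grid in $O(k)$ words and report the $t$ points in a rectangle in time $O((1+t)\log^\epsilon k)$.
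- **Alphabetic codes [11].** Ordered values with positive frequencies $f_i$ summing to $f$ have an order-preserving binary prefix code with lengths at most $\log(f/f_i)+2$.

## 4 The Tour of a Macro Scheme

Let $N=2n$, and write $x^+$ and $x^-$ for $x+1$ and $x-1$ modulo $N$. In the forest of the scheme, each copy phrase gives a node at most one child. Order the children by phrase number and the roots by position. A depth-first traversal enters and leaves each position $p$ once, at times $\mathit{in}(p),\mathit{out}(p)\in[0,N)$. Give both times the label $T[p]$. With $p+1$ taken modulo $n$, define

$$\Psi(\mathit{in}(p))=\mathit{in}(p+1),\qquad \Psi(\mathit{out}(p))=\mathit{out}(p+1).$$

The permutation $\Psi$ has two cycles, and the labels along each spell $T$. Call $y$ *regular* if $y$ and $y^+$ have the same label and $\Psi(y^+)=\Psi(y)^+$. Otherwise $y$ is a *break*.

**Lemma 3.** *There are $O(b)$ breaks.*

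*Proof.* For a position $u$, list in order the copy phrases whose sources contain $u$, and put a marker $\bot$ at both ends. Call two consecutive entries a *gap* of $u$.

At most $b$ steps $y\to y^+$ lead from the exit of a root to the entry of a root. Every other step corresponds to a gap $(j,j')$ of some position $u$, and conversely. It starts at $\mathit{out}(u-d_j)$, or at $\mathit{in}(u)$ if $j=\bot$. It ends at $\mathit{in}(u-d_{j'})$, or at $\mathit{out}(u)$ if $j'=\bot$. Both ends lie in one tree, so they have equal labels. If $u+1<n$ also has the gap $(j,j')$, its step leads from $\Psi(y)$ to $\Psi(y^+)$, and so $y$ is regular.

As $u$ goes from $0$ to $n-1$, each phrase is inserted into the list once and deleted at most once. Each such change destroys at most two gaps. The last list has at most $b+1$ gaps. Thus only $O(b)$ steps start at a break. ∎

It follows that $\Psi$ and $\Psi^{-1}$ are translations on $O(b)$ intervals, which we can choose to have constant labels. We store a move structure for each. A *finger* is a point of $[0,N)$ together with its intervals in the two structures. From a finger we can iterate $\Psi$ or $\Psi^{-1}$, obtaining each point and its label in $O(1)$ time. We can afford $O(b)$ fingers. Storing them at the phrase boundaries and at every $\lceil n/b\rceil$-th position proves part 3 of Theorem 1.

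We now turn to the identity behind counting. For a two-way infinite sequence $W$, let $W\langle i\rangle$ be $W$ recentered at $i$, that is, $W\langle i\rangle[u]=W[i+u]$. We regard the cyclic text as such a sequence.

**Lemma 4.** *For every $M\ge1$ there are $O(b)$ sequences $V_j$ and integer weights $\omega_j(i)$, for $|i|\le M$, with $|\omega_j(i)|\le N$ and the following property. Every function $F$ of a sequence $W$ that depends only on $W[-M..M)$ satisfies*

$$2\sum_{p=0}^{n-1}F(T\langle p\rangle)=\sum_j\sum_{|i|\le M}\omega_j(i)\,F(V_j\langle i\rangle).\tag{2}$$

*Using $O(b)$ words that do not depend on $M$, we can compute $V_j[-2M..2M]$ and all the weights of a given $j$ in $O(M)$ time.*

*Proof.* Let $W_x[i]$ be the label of $\Psi^i(x)$. The left side of (2) is $\sum_xF(W_x)$. Comparing coefficients shows that

$$\sum_xF(W_x)=N\,F(W_0)+\sum_{x=0}^{N-1}(x+1)\bigl(F(W_x)-F(W_{x^+})\bigr).\tag{3}$$

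Let the *splice* $Z_y$ agree with $W_y$ at negative indices and with $W_{y^+}$ at the others. If $y$ is regular, then

$$Z_{\Psi(y)}=Z_y\langle1\rangle.\tag{4}$$

Indeed, this is clear at indices below $-1$. At index $-1$ it holds because $y$ and $y^+$ have equal labels, and at the remaining indices because $\Psi(y)^+=\Psi(y^+)$.

We pass from $W_x$ to $W_{x^+}$ through $Z_x$, sliding the point of the splice. First put $y_a=\Psi^a(x)$. The sequence $Z_{y_a}\langle-a\rangle$ equals $Z_x$ for $a=0$, and agrees with $W_x$ at all indices below $a$. Hence

$$F(W_x)-F(Z_x)=\sum_{a=0}^{M-1}\Bigl(F\bigl(Z_{\Psi(y_a)}\langle-a-1\rangle\bigr)-F\bigl(Z_{y_a}\langle-a\rangle\bigr)\Bigr).$$

Next put $v_a=\Psi^{-a}(x^+)^-$, so that $v_{a-1}=\Psi(v_a^+)^-$. The sequence $Z_{v_a}\langle a\rangle$ equals $Z_x$ for $a=0$, and agrees with $W_{x^+}$ at all indices from $-a$ on. Hence

$$F(Z_x)-F(W_{x^+})=\sum_{a=1}^{M}\Bigl(F\bigl(Z_{\Psi(v_a^+)^-}\langle a-1\rangle\bigr)-F\bigl(Z_{v_a}\langle a\rangle\bigr)\Bigr).$$

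By (4), a summand vanishes unless $y_a$, respectively $v_a$, is a break. Substitute both sums into (3) and group the terms by the break $y$. Given $y$ and $a$, the multiplier $x+1$ is $\Psi^{-a}(y)+1$ in the first sum and $\Psi^a(y^+)^-+1$ in the second.

This is (2), where the $V_j$ are $W_0$ and, for each break $y$, the four splices $Z_{\Psi(y)}$, $Z_y$, $Z_{\Psi(y^+)^-}$, $Z_y$. Their symbols and weights are obtained by walking $O(M)$ steps from $O(1)$ fingers per break. ∎

The $V_j$ need not be substrings of $T$, and the weights may be negative. Evaluating (2) with a linear-time string matcher already counts a range pattern in $O(bm)$ time.

## 5 Anchors and Implicit Range Sums

We need two tools to evaluate (2) faster. The first reduces the number of relevant offsets $i$. The second sums over the remaining pairs $(j,i)$ without storing them.

### 5.1 Anchors

At scale $h$, we declare some strings of length $3h$ to be *sampled*, and fix a bound $\lambda=O(\log n)$. Position $x$ is an *anchor* of a string $S$ if either

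- windows $x$ and $x+1$ lie in $S$, and $x$ is an edge; or
- windows $x,\dots,x+h-1$ lie in $S$, the first of them is sampled, and at most $\lambda$ of them are sampled.

An anchor of $S$ remains an anchor at every occurrence of $S$ in any other string.

**Lemma 5.** *Given $n^{O(1)}$ strings of length at most $n$, there is a sampling rule, stored in $O(\log n)$ words, such that at every scale $h\le n$:*

1. *in any string, $h$ consecutive positions include at most $\lambda+2$ anchors;*
2. *every aperiodic substring of length at least $5h$ of a given string has an anchor;*
3. *the anchors of any string $S$ are computed in $O(|S|\log n)$ time.*

*At scale $1$ every window is sampled.*

*Proof.* Choose a Karp–Rabin fingerprint, modulo a prime $\pi=n^{O(1)}$ larger than $n^2$, that has no collisions among equal-length substrings of the given strings. Let $\mu=C\log n$ for a large constant $C$, and let $\lambda=\lceil2\mu\rceil$. Choose a random polynomial of degree at most $\lambda$ modulo $\pi$. Sample a window if the polynomial maps its fingerprint below $\pi\cdot\min\{1,\mu/h\}$.

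Any $h$ consecutive aperiodic windows are distinct. In the given strings, we claim that between $1$ and $\lambda$ of them are sampled. This is immediate if $h\le\mu$. Otherwise we use the Chernoff bound for limited independence [24]: a sum of $\lceil\nu\rceil$-wise independent indicators with mean $\nu$ deviates from it by $\nu/2$ with probability $e^{-\Omega(\nu)}$. By a union bound, the claim holds for all positions and scales with high probability. Fix such a polynomial.

For (1), there are at most two edges. The anchors of the second kind are all among the sampled windows counted by the first of them.

For (2), some window of the substring is aperiodic. If another one is periodic, there is an edge. Otherwise one of the first $h$ windows is sampled, and it is an anchor by the claim.

For (3), we roll the fingerprint and evaluate the polynomial at each position. To find the periodic windows, compute the shortest period of each block $S[ih..ih+2h)$. If it is at most $h$, extend it by up to $h$ positions on each side. Every window contains such a block, so Fact 2 decides whether it is periodic. ∎

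### 5.2 Implicit Range Sums

The next lemma is a version of the inversion method of Hellman [12] and Fiat and Naor [8]. We include a proof because we need all preimages and no errors.

**Lemma 6.** *Let $f$ map $[0,E)$ to $O(\log n)$-bit values, with $E\le n^{O(1)}$ and at most $K$ preimages per value. For any integer $\tau\ge1$, $O(E/\tau)$ words suffice to list the preimages of any value with $(K\tau\log n)^{O(1)}$ operations and evaluations of $f$.*

*Proof.* Pad $E$ to a power of two, using fresh values, and let $\ell=\tau\lceil\log n\rceil$. If $E\le8\ell^3K$, store nothing and scan the domain.

Otherwise let $k=\lfloor E/(4\ell^2K)\rfloor\ge\ell$. A *table* has a $2\ell$-wise independent function $\varphi$ from values to $[0,E)$, and $k$ chains $x_1,\dots,x_\ell$. Each chain has an independent uniform start, and $x_{u+1}=\varphi(f(x_u))$. A chain is *kept* if its $\ell$ values under $f$ are distinct and appear in no other chain of the table. We store $\varphi$ and the sorted pairs $(f(x_\ell),x_1)$ of the kept chains.

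Given a value $v$, look up $v$ and its next $\ell-1$ iterates under $f\circ\varphi$, and replay each chain found. This finds every preimage of $v$ that lies on a kept chain.

Fix $x$, a chain, and an index $u$. Each sequence of $\ell$ points with distinct values arises with probability $E^{-\ell}$. So with probability at least $(1-\ell^2K/E)/E\ge3/(4E)$, the chain has distinct values and $x_u=x$. Condition on such a chain. The points of another chain are uniform until it meets a value of the first chain or repeats one of its own, and after a repetition it meets no new values. It therefore meets the first chain with probability at most $\ell^2K/E$. Hence the first chain is kept with probability at least $3/4$.

These events are disjoint for different chains and indices. Thus $x$ lies on a kept chain with probability $\Omega(k\ell/E)=\Omega(1/(\ell K))$. With high probability, $O(\ell K\log n)$ independent tables cover every $x$, and we fix such tables. They occupy $O(\ell K\log n\cdot(k+\ell))=O(E/\tau)$ words. ∎

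**Lemma 7.** *Consider $E\le n^{O(1)}$ numbered items, each with an $O(\log n)$-bit integer weight and $d=O(1)$ keys from ordered sets. Suppose that an item can be computed from its number, and two keys compared, in time $t$. Then $O(E/\tau)$ words suffice to return the total weight in any box, that is, any product of $d$ intervals, in time $t(\tau\log n)^{O(1)}$.*

*Proof.* Let $K=\tau\lceil\log n\rceil^d$. If $E\le K$, scan the items. Otherwise build a range tree, breaking ties by item number. A node has a set of items and a dimension. If the set has at most $K$ items, the node is a *bucket* and stores no items. Any other node stores its total weight and the numbers of its least, median and greatest items in its dimension. It has two children for the two halves and, unless the dimension is $d$, a child with the same set in the next dimension.

Nodes with the same dimension and the same depth in each dimension form a *layer*. There are $O(\log^dn)$ layers. The sets in a layer are disjoint and have size $\Omega(K)$, so the tree takes $O(E/\tau)$ words.

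For each layer, map an item to its bucket in that layer, or to a private value if it has none. One descent of the tree evaluates this function. Apply Lemma 6 to it with parameter $\tau\lceil\log n\rceil^d$. A query runs the usual range tree search, which visits $O(\log^dn)$ nodes. When it reaches a bucket, it lists the items by inversion and tests each against the box. ∎

## 6 Counting

**Lemma 8.** *With $O(b)$ words we can count the occurrences of a range pattern in $\tilde O(m)$ time.*

*Proof.* If $b<\log n$, we evaluate (2) directly. Otherwise we apply Lemma 5 to $T$, and treat each scale $h\le n$ that is a power of two, with $M=16h$.

The *items* of a scale are the pairs $(j,i)$ such that $|i|\le M$ and $i$ is an anchor of $V_j$. An item stands for the sequence $W=V_j\langle i\rangle$ and has weight $\omega_j(i)$. We number it by $j$ and the rank of $i$ among these anchors, filling unused numbers with items of weight zero. There are $O(b\log n)$ items, and each is computed from its number in $\tilde O(h)$ time. We build $O(1)$ structures of Lemma 7 per scale, with $\tau=\lceil\log n\rceil^2$ and the keys given below. Over all the scales they take $O(b)$ words.

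If $m\ge7$, we use the scale with $5h\le|Q|<10h$, and otherwise $h=1$. In both cases $m\le12h$. We distinguish three cases.

**Case 1: an offset $a\le\max\{0,m-2\}$ is known to be an anchor at every match of $\Pi$ in any sequence.** This holds if $Q$ has an anchor. It also holds with $a=0$ if $m<7$, since at scale $1$ every position of an infinite sequence is an anchor.

Let $F(W)=1$ if $W[-a..m-a)$ matches $\Pi$, and $0$ otherwise. The left side of (2) is twice the answer, and only items contribute to the right side. Give an item the keys $W[0]W[-1]\cdots W[-M+1]$ and $W[1..M)$, ordered lexicographically by $<_L$ and $<_R$, respectively. The condition $F(W)=1$ restricts each key to an interval, so one box query gives the answer.

**Case 2: $m\ge7$, and $Q$ is aperiodic and has no anchor.** By Lemma 5, $Q$ does not occur in $T$, and the answer is $0$.

**Case 3: $m\ge7$, and $Q$ is periodic and has no anchor.** Split $I$ into the symbol that continues the period of $Q$ to the left, if it belongs to $I$, and at most two other intervals. Split $J$ likewise. This gives at most nine patterns. If an end of such a pattern breaks the period, Fact 2 shows that offset $0$, or offset $m-1-3h$, is an edge at every match. Then Case 1 applies.

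There remains at most one ordinary periodic pattern $P$. Let it have root $R$ and shape $(\alpha_0,q_0,\beta_0)$. Put $\kappa=\lfloor12h/|R|\rfloor+2$, so that $\kappa\ge q_0+2$ and $12h\le|R^\kappa|\le14h$. We first count $R^\kappa$ and then correct the result.

By Fact 2, each $V_j$ has $O(1)$ roots $R$ whose power $R^\kappa$ occurs at an offset in $[-M,M]$. Form a second set of $O(b)$ items $(j,R)$. The key of such an item is $R$, and its weight is the sum of $\omega_j(i)$ over those offsets. It is computed in $\tilde O(h)$ time. By (2), one query on this set counts $R^\kappa$ in $T$.

Every occurrence of $P$ or $R^\kappa$ lies in a unique run with root $R$. By (1), in such a run of shape $(\alpha,q,\beta)$, the occurrences of $P$ outnumber those of $R^\kappa$ by

$$\begin{cases}\max\{0,\;q-q_0+1-[\alpha<\alpha_0]-[\beta<\beta_0]\}&\text{if }q<\kappa,\\ \kappa-q_0-[\alpha<\alpha_0]-[\beta<\beta_0]&\text{if }q\ge\kappa.\end{cases}$$

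Charge the last term of the second line to the right edge of the run, and everything else to its left edge. If $W$ is centered at a left edge, $W[-M..M)$ determines the root, $\alpha$ and $\min\{q,\kappa\}$, and also $\beta$ when $q<\kappa$. If $W$ is centered at a right edge, it determines the root, $\beta$, and whether $q\ge\kappa$. So the charge defines a function $F$ of $W[-M..M)$ that vanishes unless $0$ is an edge, and (2) applies.

Use the kind of edge and the values just listed as the keys of an item, with dummy values where they are undefined. Then $F$ is supported on $O(1)$ boxes, and on each it is an affine function of $\min\{q,\kappa\}$. We obtain its sum with $O(1)$ queries on two structures, with weights $\omega_j(i)$ and $\omega_j(i)\min\{q,\kappa\}$. ∎

## 7 Locating

To locate, we must search for every suffix of the pattern among the strings that start at phrase boundaries. Separate searches could read $\Theta(m^2)$ symbols. The following lemma lets the searches share their work.

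**Lemma 9.** *Let $X_1\le\dots\le X_g$ be $g\le n$ strings of length at most $n$, padded indefinitely with a least symbol $\#$. Suppose that any prefix of length $\ell$ can be read in $O(\ell)$ time. With $O(g)$ further words, given $Q[0..m)$ with $m\le n$, we can compute for all $i$ the numbers of indices $j$ with $X_j[0..m-i)<Q[i..m)$ and with $X_j[0..m-i)\le Q[i..m)$, in total time $\tilde O(m)$.*

These two numbers delimit the *range* of $Q[i..m)$, which may be empty. If $g<\log n$, we run a linear-time prefix-matching algorithm on $Q$ and each $X_j[0..m)$. So assume $g\ge\log n$, and apply Lemma 5 to the strings $X_j[0..n)$. Sections 7.1–7.3 prove the lemma.

### 7.1 Records

Let $\Lambda=\lceil\log n\rceil\ge8$, and put $h_t=\Lambda^t$, $L_t=5h_t$ and $D_t=2L_{t+1}$. We use the $O(\log n/\log\log n)$ *levels* $t\ge0$ with $L_t\le n$. Level $t$ works at scale $h_t$. It gives each $X=X_j$ a *group* $G_t(j)$ and an *extension* $E_t(j)$, according to the prefix $U=X[0..L_t)$.

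- **$U$ has an anchor.** We call $X$ *anchored*. Let $Y$ be the prefix of $U$ that ends with the window of its first anchor. The extension consists of the $D_t$ symbols of $X$ after $Y$. Build the trie of the reversed prefixes $Y$ of all anchored strings. Decompose it into heavy paths, weighting each node by the number of strings in its subtree. The group of $X$ is the heavy path containing the node of $Y$. Its *light depth*, at most $\log g$, is the number of light edges above that node.

- **$U$ has no anchor.** Then $U$ is periodic, and the group is its root $R$. Let $\rho$ be the first position of $R$ in $U$, and let $q\le\infty$ be the number of consecutive copies of $R$ in $X$ from $\rho$ on. If $q|R|\ge D_t$, we call $X$ *unbroken*, and its extension is empty. Otherwise $X$ is *broken*, and its extension consists of the $D_t$ symbols after those copies. A broken string is *low* or *high* as the first $|R|$ symbols of its extension are smaller or larger than $R$.

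In each group, build an alphabetic code for the distinct extensions, with their frequencies in that group. The *record* of $(j,t)$ holds the type of $X_j$ and the codeword of its extension. It also holds the light depth if $X_j$ is anchored, and $q$ if it is broken. Each field is preceded by its length, in $O(\log\log n)$ bits.

We concatenate the records of each $j$ and keep one pointer per $j$, so any record is found in $O(\log n)$ time. The groups, tries and code tables are not stored. The search only compares codewords and never decodes them.

### 7.2 Search

At the start of round $t$, we know for each $i$ the range of $Q[i..i+\ell_i)$, for some length with $\min\{L_t,m-i\}\le\ell_i\le2L_t$. Direct binary searches establish this for $t=0$. If the range is empty or $\ell_i=m-i$, it is the final answer for $i$. Otherwise $i$ is *active*.

All the strings in the range of an active $i$ have the prefix $U=Q[i..i+L_t)$. From the anchors of $Q$ we find whether $U$ has an anchor and, if so, the length of $Y$. We divide the active indices into *classes*. Each class has a position $A$ in $Q$, and each pair $(i,j)$ with $j$ in the range of $i$ gets a *key*.

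- For anchored indices, let $A=i+|Y|$. A class consists of the indices with the same $A$ and the same light depth, which we read from any record in the range. The strings $Y=Q[i..A)$ of a class are suffixes of one another, so their nodes lie on one downward path of the trie. Since their light depths agree, they belong to one group. The key of $(i,j)$ is the codeword of $j$, padded with zeros to a fixed length.

- For the other indices, a class consists of those in one block $[uh_t,(u+1)h_t)$. By Fact 2, their prefixes $U$ lie in one periodic substring of $Q$, with some root $R$, and so they belong to one group. Let $A$ be the first position from $(u+1)h_t$ on where $R$ occurs. Then $A-i<2h_t$. If $X_j$ is broken, $X_j[A-i..)$ begins with $R^{q'}E_t(j)$, where $q'=q-(A-i-\rho)/|R|$. The key is $(0,q',\text{codeword})$ if $X_j$ is low and $(2,-q',\text{codeword})$ if it is high. If $X_j$ is unbroken, the key is $(1,0,0)$, and $X_j[A-i..)$ agrees with $R^\infty$ for at least $L_{t+1}$ symbols.

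In both cases $X_j[0..A-i)=Q[i..A)$. Moreover, within a class, the next $L_{t+1}$ symbols of $X_j$ are a lexicographically nondecreasing function of the key. Put $e=\min\{m,A+L_{t+1}\}$. The outcome of comparing $X_j[0..e-i)$ with $Q[i..e)$ is then a monotone function of the key, common to the whole class. For fixed $i$, the keys are nondecreasing in $j$.

Regard the keys as $O(\log n)$-bit integers. We find the two thresholds where the outcome changes by binary search on their values. To test a value $\theta$, we search every range of the class to find a pair with the least key that is at least $\theta$. If there is one, we read that single string and compare it with $Q[i..e)$. The two thresholds then give the new range of every $i$ in the class, with $\ell_i=e-i$. This restores the invariant.

A class with $k$ indices costs $\tilde O(k+L_{t+1})$ time. If some index is active, then $m>L_t$, and Lemma 5 shows that there are $\tilde O(m/h_t)$ classes. Since $L_{t+1}=5\Lambda h_t$, each round takes $\tilde O(m)$ time, and so does the whole search.

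### 7.3 Space

The types, light depths and field lengths take $O(\log\log n)$ bits per record, and hence $O(\log n)$ bits per string.

Next consider the exponents. Suppose that $X_j$ is broken at levels $t$ and $t'\ge t+2$. Its period at level $t$ fails within the first $D_t+2h_t<L_{t'}$ symbols. By Fact 2, its root at level $t'$ must then be longer than $h_t$. So its exponent at level $t'$ is less than $D_{t'}/h_t$, and takes $O((t'-t)\log\Lambda)$ bits. Summing over the consecutive broken levels of each parity gives $O(\log n)$ bits per string.

It remains to bound the codewords. Choose $j$ uniformly, and let $\mathcal H$ denote Shannon entropy. The average codeword length at level $t$ is at most $\mathcal H(G_t,E_t)-\mathcal H(G_t)+2$. We claim that, whenever level $t+2$ exists,

$$\mathcal H(G_t,E_t)\le\mathcal H(G_{t+2})+O(\log\log n).\tag{5}$$

Fix a group of level $t+2$. There is a string $S$ of length at most $5h_{t+2}$ that contains the prefix of length $3h_{t+2}$ of every member. For a heavy path, take the longest $Y$ of a member, since the others are suffixes of it. For a root $R$, take the prefix of $R^\infty$ of length $4h_{t+2}$. Place each member at an occurrence of its prefix in $S$. As $L_t+2D_t\le3h_{t+2}$, this prefix includes every symbol used in the definitions of level $t$.

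Divide the members into classes by the rule of round $t$, with $S$ in place of $Q$. There are $O(\lambda\Lambda^2\log n)$ classes, and $G_t$ is constant on each. In an anchored class, $E_t=S[A..A+D_t)$. In any other class, $E_t$ is either empty or consists of the $D_t$ symbols of $S$ after the consecutive copies of the root that start at $A$. Thus $(G_t,E_t)$ takes only $\log^{O(1)}n$ values on the group, which proves (5).

By (5), the sum of the average codeword lengths telescopes. The entropies left over, and those of the last two levels, are each at most $\log g$. The error terms add up to $O(\log n)$. The records therefore occupy $O(g\log n)$ bits, and Lemma 9 is proved.

### 7.4 Reporting the Occurrences

**Lemma 10.** *With $O(b)$ words we can locate a range pattern in time $\tilde O(m)+O(occ\log^\epsilon n)$, and a single symbol in time $O(1+occ\log\log n)$.*

*Proof.* Following [13], call an occurrence *secondary* if it lies inside a copy phrase, and *primary* otherwise. The primary occurrences of a symbol are explicit phrases, which we keep in one list per symbol.

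For $m\ge2$, a primary occurrence crosses a boundary. For each boundary take two strings: the reversed phrase before it, ordered by $<_L$, and the text suffix after it, ordered by $<_R$. Their ranks form a point, which we store for range reporting. Fingers give the access required by Lemma 9 on both sets.

Query the suffixes with $Q\cdot\min J$ and $Q\cdot\max J$. Query the reversed phrases with the reverse of $Q$ followed by $\min I$ and by $\max I$. For each $1\le i<m$, this gives a rectangle containing exactly the boundaries whose preceding phrase ends with a match of $\Pi[0..i)$ and whose suffix begins with a match of $\Pi[i..m)$. Reporting these rectangles finds each primary occurrence once, at its first boundary.

Keep the sources sorted by starting position, with a range maximum structure on their ends. For each occurrence found, one predecessor search and repeated range maxima list the sources that contain it. Each such source yields a secondary occurrence, which we process in the same way. Every secondary occurrence is the copy of exactly one occurrence, and by acyclicity these copies lead back to a primary one. So each occurrence is reported exactly once. ∎

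## 8 Linear Search Time

We now remove the factor that multiplies $m$. Let $c_0$ be such that the terms $\tilde O(m)$ in Lemmas 8 and 10 are $O(m\log^{c_0}n)$, and let $s=\lceil\log^{c_0+1}n\rceil$. Patterns shorter than $7s$ are handled by those lemmas in $\log^{O(1)}n$ time. For the others we use a second index, built on a shortened text. Throughout this section the scale is $s$.

### 8.1 The Shortened Text

Order the distinct windows of the cyclic text at random. Position $x$ is a *cut* if

- $T[x]=\diamond$; or
- $x$ or $x+2s-1$ is an edge; or
- window $x+s$ is the least of some $s$ consecutive aperiodic windows.

This depends only on $T[x..x+5s)$, which we call a *context* when $x$ is a cut. A periodic string without $\diamond$ contains no context.

Conversely, every aperiodic substring of length at least $7s$ contains a context. If it has an edge $u$, the context of $u$ or that of $u-2s+1$ fits inside it. Otherwise all its windows are aperiodic, and the least of its windows $s,\dots,2s-1$ provides a context.

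We next bound the number of cuts. Any $s$ consecutive positions include $O(1)$ cuts of the first two kinds. For a cut of the third kind, window $x+s$ is the least of $\lceil s/2\rceil$ consecutive aperiodic windows that begin or end with it. These windows are distinct, so this has probability at most $4/s$. Among any $\lceil s/2\rceil$ consecutive windows, such a window is also a prefix or suffix minimum of the aperiodic ones. A random order has $O(\log n)$ such minima with high probability. We can thus fix an order for which

- any $s$ consecutive positions include $O(\log n)$ cuts, and
- $O(b)$ cuts lie within distance $5s$ of the phrase boundaries, counting $0$ and $n$ as boundaries.

The cuts divide $[0,n)$ into blocks. Replace each block $[x,y)$ by a *metasymbol* that stands for the cyclic substring $T[x..y+5s)$, and prepend a new sentinel. Call the result $T'$.

**Lemma 11.** *The text $T'$ has a macro scheme with $O(b)$ phrases.*

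*Proof.* Call a block $[x,y)$ *inner* if $[x,y+5s)$ lies in one copy phrase. Shifting it to the source preserves the cuts in $[x,y]$, and so gives a block with the same metasymbol. The inner blocks of a phrase are consecutive, and so are their images. They form one copy phrase of $T'$.

Make the other blocks explicit. Each contains a boundary or ends within $5s$ of one, so there are $O(b)$ of them. The start of a copied block is mapped to its parent in $T$, so the new scheme is acyclic. ∎

In particular, there are $O(b)$ distinct metasymbols. Let $<_R$ be their lexicographic order and $<_L$ that of their reversals, both stored as arrays of ranks. We build the structures of Lemmas 8 and 10 on $T'$. Each phrase of $T'$ also stores its starting position in $T$ and, if it is a copy, its shift in $T$.

A metasymbol begins and ends with a context and contains no other. Hence no metasymbol is a proper prefix or suffix of another. We store compacted tries of the metasymbols and of their reversals. Their nodes keep string depths and leaf intervals, and find their children by perfect hashing on the first symbol. Each metasymbol keeps fingers at its two ends and at offset $5s$. It also keeps the locus of its final context in the first trie. All this takes $O(b)$ words.

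We search a trie *blindly*: we follow the branching symbols only, and then compare the query with one leaf below the node reached. This takes time linear in the length searched.

### 8.2 Pattern Search

Let $m\ge7s$. In $O(m)$ time we compute the length $e$ of the longest periodic prefix of $P$.

**Aperiodic patterns.** Suppose that $e<m$. By Fact 2, the $7s$ symbols of $P$ that precede position $\max\{e+1,7s\}$ form an aperiodic string. If $P$ occurs in $T$, this string contains a context. No context starts before it, since that context would lie in the periodic prefix. We therefore find the position $c_1$ of the first context of $P$ by testing $O(s)$ positions in the trie, in $O(s^2)$ time.

Given the position $c_i$ of a context and its locus, we descend blindly from that locus until we reach a leaf or exhaust $P$. We verify from offset $5s$ on, using the stored finger. If a whole metasymbol matches, it gives $c_{i+1}$ and the next locus, in time $O(c_{i+1}-c_i)$. If $P$ ends first, we set $k=i$ and obtain the interval $J$ of the metasymbols that begin with $P[c_k..m)$. One search in the other trie gives the interval $I$ of those that end with $P[0..c_1+5s)$. If any search fails, $P$ does not occur. These searches take $O(m)$ time in total.

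Let $Q$ consist of the $k-1$ whole metasymbols found. At every occurrence of $P$, the cuts whose contexts lie inside it are exactly those at offsets $c_1,\dots,c_k$. The $k+1$ blocks adjacent to these cuts therefore match $I\,Q\,J$. Conversely, every match of $I\,Q\,J$ in $T'$ spells an occurrence of $P$ with these cuts. So the two sets of occurrences are in bijection.

If $P$ occurs, then $k=O((m/s)\log n)$. We answer that it does not occur if $k$ exceeds this bound. Otherwise Lemma 8 counts $I\,Q\,J$ in time $O(k\log^{c_0}n)=O(m)$, and Lemma 10 locates it in time $O(m+occ\log^\epsilon n)$. A primary occurrence aligns a known $c_i$ with a boundary of $T'$, which gives its position in $T$. The stored shifts give the positions of the secondary occurrences.

**Periodic patterns.** Suppose that $e=m$, and let $P$ have root $R$ and shape $(\alpha_0,q_0,\beta_0)$. Each occurrence lies in a unique run $T[u..v)$, of length at least $7s$. Positions $u-1$ and $v-5s+1$ are consecutive cuts. So this run, with one more symbol on each side, is exactly the metasymbol of one block.

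For each metasymbol of this form we store the root and shape of its run, and its frequency in $T'$. We represent the roots by their ranks and keep one finger per root. A binary search finds the rank of $R$, or shows that $P$ does not occur, in $O(s\log n)$ time.

The count is the sum of (1) over the metasymbols with root $R$, weighted by frequency. As in Section 6, this takes $O(1)$ box queries, with the frequency and with $q$ times the frequency as weights. Lemma 7 with $\tau=1$ answers them in $\log^{O(1)}n$ time.

To locate, store these metasymbols as points $((R,q,\alpha),\beta)$ in rank space, with the first coordinate ordered lexicographically. Among those with root $R$, expression (1) is positive exactly when

$$\beta\ge\beta_0\text{ and }(q,\alpha)\ge(q_0,\alpha_0),\qquad\text{or}\qquad\beta<\beta_0\text{ and }(q,\alpha)\ge(q_0+1,\alpha_0).$$

We report these two rectangles and locate each reported metasymbol in $T'$ as a single symbol. Each of its occurrences yields a nonempty arithmetic progression of occurrences of $P$. The cost is $O(\log^\epsilon n)$ per occurrence.

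In all cases the remaining time is $O(m+\log^{O(1)}n)$. Each random choice made in the construction succeeds with constant probability and can be checked in polynomial time, so we repeat it until it succeeds. Queries use no randomness. This completes the proof of Theorem 1. ∎

## 9 Conclusions

Any macro scheme, and in particular the LZ77 parse, can be turned into an index of proportional size that counts in time $O(m+\log^{O(1)}n)$ and locates each occurrence in time $O(\log^\epsilon n)$. Neither the height of the parse nor the direction of its copies affects these bounds.

Three questions remain. First, the exponent of our additive term is large, mainly because of function inversion, and we have not tried to reduce it. Second, our construction takes expected polynomial time. It does not settle the question of Munro, Navarro and Nekrich [19] on $O(m)$ search time after deterministic linear-time preprocessing. Third, we do not know whether $O(b)$ words also suffice to access an arbitrary text position in polylogarithmic time.
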